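\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Area-minimizing Lagrangian cones]{Area-minimizing Lagrangian cones\\ and the double-covering map}
\author{Claude}
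\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the least area problem for Lagrangian discs in $\R^4$. Schoen and Wolfson showed that its solutions may have conical singularities. They found a sequence of stable cones, indexed by the pairs $(p,p+1)$, and proved that at least one of them is a minimizer, without identifying which. Here we prove that each of these cones is the unique area-minimizing Lagrangian disc with its boundary. This completes the classification of the minimizing Schoen--Wolfson cones in the class of discs. The case $p=1$ settles a conjecture in incompressible elasticity: the double-covering map is the unique minimizer of the Dirichlet energy among area-preserving maps with the same boundary values. The proof adds to the energy the largest multiple of the determinant constraint that preserves convexity along the level curves of a suitable polynomial.
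\end{abstract}

\section{Introduction}

Variational problems with a constraint on a Jacobian determinant arise in geometry as well as in mechanics. A surface in $\R^4$ is Lagrangian when its projections onto two coordinate planes have the same Jacobian, and a planar deformation of an incompressible body has Jacobian equal to one. In both settings minimizers may be singular, and explicit candidates for singular minimizers have been available for a long time.

The minimization of area among Lagrangian surfaces was developed by Schoen and Wolfson \cite{SW}. They proved that minimizers are smooth branched immersions away from finitely many points. At the exceptional points the tangent cones belong to the family
\begin{equation}\label{cone}
u_{p,q}(re^{i\theta})=\frac{r^{\sqrt{pq}}}{\sqrt{p+q}}\big(\sqrt q\,e^{ip\theta},\sqrt p\,e^{iq\theta}\big),
\end{equation}
where $p,q$ are positive integers. Such points cannot always be avoided \cite{Wo}; see \cite{GOR,Or,PR} for more recent developments. It is shown in \cite{SW} that the cones with $|p-q|\ge2$ are unstable, while those with $|p-q|=1$ are stable. It is also shown there, by an indirect argument, that \emph{at least one} of the stable cones minimizes area among Lagrangian discs. This leaves open which of them do. To our knowledge, minimality has not been established for any specific value of $p$.

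The corresponding question in elasticity concerns the double-covering map
$$
v_2(re^{i\theta})=\frac{r}{\sqrt2}\,e^{2i\theta},
$$
an example going back to Ball \cite{Ba}. This map preserves area and is Lipschitz, but it is not $C^1$. It has been conjectured to minimize the Dirichlet energy among all area-preserving maps of the disc with the same boundary values. Bevan \cite{Be} proved that $v_2$ is stationary, with a logarithmic pressure, and that it is minimizing under restrictions on the Fourier modes of the competitors. Inner and outer variations were studied in \cite{BD}, and minimality for certain energies with variable coefficients was obtained in \cite{DB}.

In this paper we answer both questions. We prove that, for every $p\ge1$, any Lagrangian disc bounded by the link of the $(p,p+1)$ cone has area at least $\pi\sqrt{p(p+1)}$, and that only the cone attains this value. The graph of $v_2$ is the $(1,2)$ cone, and the conjecture on the double-covering map follows. We obtain it not only for the Dirichlet energy, but for every convex and increasing function of the sum of the principal stretches.

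Our use of multipliers resembles an idea of Freddi, Hornung, Mora, and Paroni \cite[Section~5]{FHMP}, introduced for elastic ribbons and further used in \cite{MM,Sa}. To a quadratic form $Q$ on symmetric $2\times2$ matrices they associate the extremal multipliers
$$
\alpha^\pm=\sup\{\alpha>0:\ Q(M)\pm\alpha\det M\ge0\text{ for every }M\}.
$$
They show that the two convex functions $Q\pm\alpha^\pm(\det-z)$ carry all the information on the relaxation of $Q$ under the constraint $\det M=z$. In our problem the multiplier is unbounded, so this device cannot be applied pointwise. We work instead on closed curves, with the determinant replaced by the enclosed signed area. On a curve of length $2\pi$ the extremal multipliers are equal to $1$. The multiplier required by the $(p,q)$ cone is $q-p$. The stable cones therefore lie exactly at the threshold of convexity.

Convexity compares maps with the same parametrization of the boundary, whereas a bound on the area requires a conformal parametrization, over which we have no control. To deal with this we glue the competitor to the exterior of the cone and uniformize the resulting plane. The uniformization determines a polynomial $P$ of degree $p$, and we use $\frac1p\log|P|$ as the multiplier. The level curves of $|P|$ split at the critical points of $P$. The main new observation is that each splitting contributes a perfect square with the favourable sign.

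Several ingredients are borrowed. The logarithmic multiplier, combined with a Fourier expansion, appears in \cite{Be}. Estimates of Jacobians along the level curves of a Green function are familiar from the sharp Wente inequality \cite{To}. The passage from area to energy is a version of Morrey's lemma on $\e$-conformal maps \cite{Mo}, and $P$ is a Faber polynomial \cite{Du}. We stress that our competitors are discs. We make no claim about surfaces of higher genus or integral currents.

In Section~\ref{sec_area} we describe the admissible surfaces, and in Section~\ref{sec_results} we state the results. Section~\ref{sec_curves} deals with quadratic forms on closed curves, and Section~\ref{sec_lem} with the two inequalities that they yield on domains bounded by lemniscates. These are applied in Section~\ref{sec_ren} to maps that are conical at infinity. The results are proved in Section~\ref{sec_proofs}.

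\section{The area of a Lagrangian disc}\label{sec_area}

We identify $\R^2$ with $\C$. We denote by $B_r$ the open disc of radius $r$ centred at the origin, and set $\DD:=B_1$. For a complex-valued function $h$ we write $Jh:=\det\nabla h$.

We endow $\C^2$ with the Euclidean metric and with the symplectic form $dx_1\wedge dy_1-dx_2\wedge dy_2$. This becomes the usual form after conjugating the second coordinate. A map $u=(f,g)\in W^{1,2}_{\rm loc}(\Omega;\C^2)$, with $\Omega\subset\C$ open, is then called \emph{Lagrangian} if
$$
Jf=Jg\quad\text{a.e.\ in }\Omega.
$$
Its area and its energy are
$$
A(u;\Omega):=\int_\Omega|\partial_1u\wedge\partial_2u|\,dx,\qquad E(u;\Omega):=\frac12\int_\Omega|\nabla u|^2\,dx.
$$

\subsection*{The cones}
Let $p,q$ be relatively prime positive integers and let $\mu:=\sqrt{pq}$. The map $u_{p,q}:\C\to\C^2$ defined in \eqref{cone} is injective. It is Lagrangian, since $J(r^\mu e^{ik\theta})=\mu k\,r^{2\mu-2}$. It is also conformal, with
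\begin{equation}\label{factor}
\tfrac12|\nabla u_{p,q}|^2=|\partial_1u_{p,q}\wedge\partial_2u_{p,q}|=\mu^2|z|^{2\mu-2}.
\end{equation}
Hence $A(u_{p,q};B_r)=\pi\mu r^{2\mu}$. We set $C_{p,q}:=u_{p,q}(\DD)$.

We denote by $\mathcal A_{p,q}$ the set of Lagrangian maps $u\in W^{1,2}(\DD;\C^2)$ whose trace has the form
\begin{equation}\label{trace}
u(e^{i\theta})=u_{p,q}\big(e^{i(\theta+\psi(\theta))}\big)
\end{equation}
for some continuous $2\pi$-periodic function $\psi:\R\to\R$. This includes all the continuous, weakly monotone, positively oriented parametrizations of the boundary. The maps in $\mathcal A_{p,q}$ need not be continuous, nor immersions.

\section{The minimality results}\label{sec_results}

\begin{theorem}\label{main}
Let $p\ge1$ and $q=p+1$. For every $u\in\mathcal A_{p,q}$ we have
$$
A(u;\DD)\ge\pi\sqrt{pq}=A(u_{p,q};\DD).
$$
If equality holds, then $u$ parametrizes the cone, in the sense that
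\begin{equation}\label{measure}
\int_\DD\phi(u)\,|\partial_1u\wedge\partial_2u|\,dx=\int_{C_{p,q}}\phi\,d\mathcal H^2
\end{equation}
for every bounded continuous function $\phi:\C^2\to\R$.
\end{theorem}

Exchanging the two coordinates exchanges $p$ and $q$, and $C_{1,1}$ is a flat disc. Moreover, by \cite[Section~7]{SW}, if $|p-q|\ge2$ the area of the cone can be decreased by a compactly supported Hamiltonian variation. We thus have the following classification.

\begin{corollary}
Let $p,q$ be relatively prime positive integers. The cone $C_{p,q}$ minimizes area in $\mathcal A_{p,q}$ if and only if $|p-q|\le1$.
\end{corollary}

We now turn to incompressible elasticity. For an integer $N\ge1$ let $v_N(re^{i\theta}):=N^{-1/2}re^{iN\theta}$ and
$$
\mathcal V_N:=\{v\in W^{1,2}(\DD;\C):\ Jv=1\text{ a.e.\ in }\DD,\ v=v_N\text{ on }\partial\DD\}.
$$
We denote by $\sigma_1(M),\sigma_2(M)$ the singular values of a matrix $M\in\R^{2\times2}$. If $\det M=1$, then $\sigma_1+\sigma_2=\sqrt{2+|M|^2}$.

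\begin{theorem}\label{double}
Let $w:[2,+\infty)\to\R$ be convex and strictly increasing, and let $W(M):=w(\sigma_1(M)+\sigma_2(M))$ for $\det M=1$. Then $v_2$ is the unique minimizer of $\int_\DD W(\nabla v)\,dx$ in $\mathcal V_2$.
\end{theorem}

\begin{example}
The choice $w(t)=t^2-2$ gives the neo-Hookean energy $W(M)=|M|^2$. Hence
$$
\int_\DD|\nabla v|^2\,dx\ge\frac{5\pi}2\qquad\text{for every }v\in\mathcal V_2,
$$
with equality only for $v=v_2$. This is the conjecture examined in \cite{Be}.
\end{example}

\begin{example}
The Ogden energies $W=\sigma_1^a+\sigma_2^a$ with $a\ge1$ are also covered. Indeed, in this case $w(2\cosh\tau)=2\cosh a\tau$, so that $w'(2\cosh\tau)=a\sinh a\tau/\sinh\tau$. This is positive and nondecreasing for $\tau>0$.
\end{example}

The identity $v_1$ minimizes the Dirichlet energy in $\mathcal V_1$, because it is harmonic. The remaining coverings behave like the unstable cones.

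\begin{proposition}\label{unstable}
If $N\ge3$, then $v_N$ does not minimize the Dirichlet energy in $\mathcal V_N$.
\end{proposition}

In Sections~\ref{sec_curves}--\ref{sec_ren} we fix $p\ge1$ and set
$$
q:=p+1,\qquad\mu:=\sqrt{pq},\qquad u_0:=u_{p,q}.
$$

\section{Extremal multipliers on closed curves}\label{sec_curves}

Let $L>0$. We consider complex-valued functions of $\beta\in\R/L\Z$, with the product $\langle h_1,h_2\rangle:=\int_0^Lh_1\overline{h_2}\,d\beta$ and the associated norm. The operator $D:=-i\,d/d\beta$ is self-adjoint, with eigenfunctions $e^{ik\beta}$ and eigenvalues $k\in\frac{2\pi}L\Z$. The quantity
$$
\langle Dh,h\rangle=\Im\int_0^L\overline h\,h'\,d\beta
$$
is twice the signed area enclosed by $h$, and plays the role of the determinant. By Parseval's identity, the analogues of the constants $\alpha^\pm$ of \cite{FHMP} are
$$
\sup\big\{\alpha>0:\ \|Dh\|^2\pm\alpha\langle Dh,h\rangle\ge0\text{ for every }h\big\}=\frac{2\pi}L.
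$$
From now on we assume $L\le2\pi$. Then every eigenvalue satisfies $k=0$ or $|k|\ge1$, and
\begin{equation}\label{wirt}
|\langle Dh,h\rangle|\le\|Dh\|^2,\qquad D(D+1)\ge0,\qquad D(D-1)\ge0.
\end{equation}

We shall need a rational substitute for the square root of $D(D-1)$. We set
$$
m(k):=\frac{2\mu\,k(k-1)}{(p+q)k-q},\qquad s:=\frac q{p+q}\in(0,1).
$$

\begin{lemma}\label{symbol}
We have $m(q)=\mu$ and
\begin{equation}\label{partial}
m(k)=\frac{2\mu}{p+q}\Big(k+s-1-\frac{s(1-s)}{k-s}\Big).
\end{equation}
If $k=0$ or $|k|\ge1$, then $m(k)^2\le k(k-1)$ and $|m(k)|\le\sqrt2\,k^2$.
\end{lemma}

\begin{proof}
The first claim follows from $p+q-1=2p$, and \eqref{partial} from the identity $k(k-1)=(k-s)(k+s-1)-s(1-s)$. Since $q-p=1$, we have
$$
\big((p+q)k-q\big)^2-4pq\,k(k-1)=(k-q)^2\ge0.
$$
This gives $m(k)^2\le k(k-1)$ whenever $k(k-1)\ge0$. Finally, $k(k-1)\le2k^4$ if $k=0$ or $|k|\ge1$.
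\end{proof}

The only nonlocal term in $m(D)$ is the resolvent $(D-s)^{-1}$. It is bounded on $L^2$, because $s$ is not an eigenvalue. The next lemma describes what happens to it when a closed curve splits in two. Given an interval $I$ of length at most $2\pi$ and $h\in L^2(I;\C)$, we set
$$
\RR_I(h):=\langle(D-s)^{-1}h,h\rangle,
$$
where $D$ acts on $I$ with periodic boundary conditions.

\begin{lemma}\label{split}
Let $0<L_1<L\le2\pi$ and $h\in L^2((0,L);\C)$. Then
$$
\RR_{(0,L)}(h)\ge\RR_{(0,L_1)}(h)+\RR_{(L_1,L)}(h).
$$
\end{lemma}

\begin{proof}
We first compute $\RR_I$ for $I=(\beta_0,\beta_1)$. Let
$$
H(\beta):=\int_{\beta_0}^\beta e^{-is\xi}h(\xi)\,d\xi,\qquad X:=H(\beta_1),\qquad a:=\frac{s(\beta_1-\beta_0)}2\in(0,\pi).
$$
The solutions of $(D-s)y=h$ are the functions $y=e^{is\beta}(y_0+iH)$ with $y_0\in\C$. The condition $y(\beta_0)=y(\beta_1)$ gives $y_0=-\frac12(\cot a+i)X$. The number $\langle y,h\rangle=y_0\overline X+i\int_IH\overline{H'}\,d\beta$ is real, and therefore
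\begin{equation}\label{res}
\RR_I(h)=\Im\int_I\overline HH'\,d\beta-\frac12\cot a\,|X|^2.
\end{equation}

Let now $(H_1,X_1,a_1)$, $(H_2,X_2,a_2)$, and $(H,X,a)$ correspond to $(0,L_1)$, $(L_1,L)$, and $(0,L)$, respectively. Then $a=a_1+a_2$ and $X=X_1+X_2$. Moreover, $H=H_1$ on the first interval and $H=X_1+H_2$ on the second. By \eqref{res} the difference between the two sides of the inequality is
$$
\Im(\overline{X_1}X_2)-\cot a\,\Re(\overline{X_1}X_2)+\frac{\cot a_1-\cot a}2|X_1|^2+\frac{\cot a_2-\cot a}2|X_2|^2.
$$
The first two terms add up to $-\Re(e^{ia}\overline{X_1}X_2)/\sin a$. We also have $\cot a_1-\cot a=\sin a_2/(\sin a_1\sin a)$, and similarly with the indices exchanged. Thus the difference equals
$$
\frac{|X_1\sin a_2-e^{ia}X_2\sin a_1|^2}{2\sin a\,\sin a_1\sin a_2}.
$$
This is nonnegative, since $a$, $a_1$, and $a_2$ belong to $(0,\pi)$.
\end{proof}

\section{Quadratic functionals on lemniscate domains}\label{sec_lem}

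Let $P$ be a monic polynomial of degree $p$ in the variable $w\in\C$. We set
$$
\la:=\frac1p\log|P|,\qquad d\beta:=\frac1p\,d\arg P,\qquad\Omega_t:=\{\la<t\},\qquad\Gamma_t:=\{\la=t\}.
$$
We call $t\in\R$ \emph{critical} if $\Gamma_t$ contains a zero of $P'$, and \emph{regular} otherwise.

Let $t$ be regular. Each component of $\Gamma_t$ is a smooth Jordan curve, which by the maximum principle bounds a component of $\Omega_t$. If this component contains $n$ zeros of $P$, counted with multiplicity, then the curve has length $2\pi n/p$ with respect to $d\beta$. In particular, each curve has length at most $2\pi$, and the lengths add up to $2\pi$.

If $(t_1,t_2)$ contains no critical value, then $\{t_1<\la<t_2\}$ is a disjoint union of annuli. On each of them $\la+i\beta$ is a conformal map onto a cylinder $(t_1,t_2)\times\R/L\Z$, where $L\le2\pi$. The derivatives $\partial_\la$ and $D=-i\partial_\beta$ are taken in these coordinates. We write $\langle\cdot,\cdot\rangle_t$ and $\|\cdot\|_t$ for the product and the norm of $L^2(\Gamma_t,d\beta)$.

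Let $T$ be larger than all the critical values. Then $\Gamma_T$ is a single curve. On it we define $\beta$ modulo $2\pi$ by $e^{\la+i\beta}=P^{1/p}$, using the branch that is asymptotic to $w$ at infinity. For $h\in W^{1,2}(\Omega_T;\C)$ we set
\begin{equation}\label{Qdef}
Q_\pm(h):=\int_{\Omega_T}|\nabla h|^2\,dx\pm2\int_{-\infty}^T\Big(\int_{\Omega_t}Jh\,dx\Big)dt.
\end{equation}
If $h$ is smooth, Stokes' theorem and the conformal invariance of the Dirichlet integral give
\begin{equation}\label{stokes}
2\int_{\Omega_t}Jh\,dx=\langle Dh,h\rangle_t,\qquad\int_{\Omega_T}|\nabla h|^2\,dx=\int_{-\infty}^T\big(\|\partial_\la h\|_t^2+\|Dh\|_t^2\big)\,dt.
\end{equation}
By \eqref{wirt} it follows that
$$
2\int_{-\infty}^T\Big|\int_{\Omega_t}Jh\,dx\Big|\,dt\le\int_{\Omega_T}|\nabla h|^2\,dx.
$$
This bound extends to every $h\in W^{1,2}(\Omega_T;\C)$ by Fatou's lemma. Hence $Q_\pm$ are well defined and continuous quadratic forms. The multiplier terms cancel under the constraint, that is,
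\begin{equation}\label{cancel}
Q_+(f)+Q_-(g)=2E(u;\Omega_T)\qquad\text{if }u=(f,g)\text{ is Lagrangian.}
\end{equation}

\begin{proposition}\label{two}
Let $h\in W^{1,2}(\Omega_T;\C)$ and let $\sum_{k\in\Z}h_ke^{ik\beta}$ be its trace on $\Gamma_T$. Then
$$
Q_+(h)\ge2\pi\mu\,|h_p|^2\qquad\text{and}\qquad Q_-(h)\ge2\pi\sum_{k\in\Z}m(k)|h_k|^2.
$$
\end{proposition}

\begin{proof}
The right-hand sides are continuous with respect to the $H^{1/2}$ norm of the trace. By density we may thus assume that $h\in C^\infty(\C;\C)$.

For such an $h$, the last term in \eqref{Qdef} is $\pm2\int(T-\la)^+Jh\,dx$. It follows that both sides of each inequality vary continuously under small perturbations of the coefficients of $P$. We may therefore assume that $P'$ has simple zeros, at which $P$ takes distinct values. After adding a small constant to $P$, we may also assume that these values have distinct and nonzero moduli. Then each critical level contains exactly one zero of $P'$.

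By \eqref{stokes} we have
$$
Q_\pm(h)=\int_{-\infty}^Te_\pm(t)\,dt,\qquad e_\pm(t):=\|\partial_\la h\|_t^2+\langle D(D\pm1)h,h\rangle_t\ge0.
$$
For regular $t$ we define
$$
\Lambda_+(t):=\frac\mu{2\pi}\big|\langle h,e^{ip\beta}\rangle_t\big|^2,\qquad\Lambda_-(t):=\langle m(D)h,h\rangle_t.
$$
Here $e^{ip\beta}=P/|P|$ is single-valued on every component of $\Gamma_t$. We have to show that $\Lambda_\pm(T)\le Q_\pm(h)$. We claim that
\begin{enumerate}
\item[(a)] $\Lambda_\pm'\le e_\pm$ on every interval of regular values;
\item[(b)] $\Lambda_\pm(t_0+)\le\Lambda_\pm(t_0-)$ at every critical value $t_0$;
\item[(c)] $|\Lambda_\pm(t)|\le C\|Dh\|_t^2$ for every regular $t$.
\end{enumerate}
By (c) and \eqref{stokes} the functions $\Lambda_\pm$ are integrable near $-\infty$. So they tend to zero along some sequence $t_j\to-\infty$. Integrating (a) over $(t_j,T)$ and using (b), we then reach the conclusion.

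We first prove the claim for $\Lambda_+$. Let $c(t):=\langle h,e^{ip\beta}\rangle_t$, so that $c'(t)=\langle\partial_\la h,e^{ip\beta}\rangle_t$. The function $e^{ip\beta}$ has squared norm $2\pi$ and is an eigenfunction of $D$ with eigenvalue $p$. This gives (c). It is also an eigenfunction of the nonnegative operator $D(D+1)$, with eigenvalue $\mu^2$. Hence
$$
\Lambda_+'\le\frac1{2\pi}\big(|c'|^2+\mu^2|c|^2\big)\le e_+,
$$
which is (a). Finally,
$$
c(t)=\frac1p\int_0^{2\pi}e^{-i\gamma}\sum_{P(w)=e^{pt+i\gamma}}h(w)\,d\gamma.
$$
This is continuous on $\R$, because the roots of a monic polynomial depend continuously on its coefficients. Thus (b) holds with equality.

We now consider $\Lambda_-$. Property (c) follows from Lemma~\ref{symbol}. By the same lemma,
$$
\Lambda_-'=2\Re\langle m(D)h,\partial_\la h\rangle_t\le\|\partial_\la h\|_t^2+\|m(D)h\|_t^2\le e_-,
$$
which is (a). To prove (b), we use \eqref{partial} to write
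\begin{equation}\label{Lminus}
\frac{p+q}{2\mu}\,\Lambda_-(t)=\langle Dh,h\rangle_t+(s-1)\|h\|_t^2-s(1-s)\langle(D-s)^{-1}h,h\rangle_t.
\end{equation}
The first term on the right is continuous in $t$ by \eqref{stokes}. The second is continuous for the same reason as $c$.

Let $t_0$ be critical and let $w_0\in\Gamma_{t_0}$ be the zero of $P'$. The component of $\Gamma_{t_0}$ through $w_0$ consists of two loops meeting only at $w_0$. By the maximum principle, each loop bounds a component of $\Omega_{t_0}$. Let $L_1$ and $L-L_1$ be their lengths with respect to $d\beta$, so that $L\le2\pi$. As $t\uparrow t_0$, two components of $\Gamma_t$ converge to the two loops. As $t\downarrow t_0$, one component of $\Gamma_t$ converges to the closed curve that runs through both loops in succession, starting from $w_0$. These convergences are uniform in the parameter $\beta$, since the parametrizations are given by branches of $P^{-1}(e^{p(t+i\beta)})$. The other components of $\Gamma_t$ vary smoothly across $t_0$.

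Regarding $h$ along the two loops as a function on $(0,L)$, we conclude that the jump of $\langle(D-s)^{-1}h,h\rangle_t$ at $t_0$ is
$$
\RR_{(0,L)}(h)-\RR_{(0,L_1)}(h)-\RR_{(L_1,L)}(h).
$$
This is nonnegative by Lemma~\ref{split}, and (b) follows from \eqref{Lminus}.
\end{proof}

Since $m(q)=\mu$, Proposition~\ref{two} has the following consequence. If $(f,g)\in W^{1,2}(\Omega_T;\C^2)$ is any map, not necessarily Lagrangian, with trace $u_0(e^{T+i\beta})$, then
\begin{equation}\label{key}
Q_+(f)+Q_-(g)\ge2\pi\mu\,e^{2\mu T}\Big(\frac q{p+q}+\frac p{p+q}\Big)=2\pi\mu\,e^{2\mu T}.
\end{equation}

\begin{remark}
For $p=1$ there are no critical levels, and Lemma~\ref{split} is not used. In particular, it is not needed for Theorem~\ref{double}.
\end{remark}

\section{The renormalized energy}\label{sec_ren}

Let $\vartheta:=\frac\mu2|z|^{2\mu}\,d\arg z$, which is a one-form on $\C\setminus\{0\}$. By \eqref{factor}, $d\vartheta$ is the area form induced by $u_0$. Hence, for every smooth map $G$ from a planar domain $\Omega$ into $\C\setminus\{0\}$, the map $u_0\circ G$ is Lagrangian and
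\begin{equation}\label{defect}
E(u_0\circ G;\Omega)=\int_\Omega G^*d\vartheta+2\mu^2\int_\Omega|G|^{2\mu-2}|\overline\partial G|^2\,dx.
\end{equation}

We say that a map $U\in W^{1,2}_{\rm loc}(\C;\C^2)$ is \emph{conical at infinity} if $U=u_0\circ F$ outside a compact set, where $F$ is holomorphic there and $F(w)=w+O(1/w)$. Its renormalized energy is
\begin{equation}\label{ren}
\EE(U):=E(U;\Omega)-\int_{\partial\Omega}F^*\vartheta.
\end{equation}
Here $\Omega$ is any smooth Jordan domain such that, in a neighbourhood of $\C\setminus\Omega$, the function $F$ is holomorphic and nonvanishing and $U=u_0\circ F$. By \eqref{defect} and Stokes' theorem, the value does not depend on $\Omega$.

\begin{proposition}\label{renorm}
Let $U$ be Lagrangian and conical at infinity. Then $\EE(U)\ge0$. If $\EE(U)=0$, then $F(w)=w$ and $U=u_0$.
\end{proposition}

\begin{proof}
Let $P$ be the polynomial part of the Laurent expansion of $F^p$ at infinity. It is monic of degree $p$, and $F^p=P+O(1/w)$. We use the notation of Section~\ref{sec_lem} for this polynomial. Near infinity $\zeta:=\la+i\beta$ is a conformal coordinate, defined modulo $2\pi i$. Since $F^p/P=1+O(|w|^{-q})$, we can write
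$$
F=e^{\zeta+\eta},\qquad\text{with $\eta$ holomorphic and }|\eta|\le Ce^{-q\la}.
$$

Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ near $(-\infty,-1]$ and to $0$ near $[0,+\infty)$. For $T$ large we set $G_T:=\exp(\zeta+\chi(\la-T)\eta)$ and
$$
U_T=(f_T,g_T):=\begin{cases}U&\text{in }\Omega_{T-1},\\ u_0\circ G_T&\text{in }\Omega_T\setminus\Omega_{T-1}.\end{cases}
$$
The map $U_T$ belongs to $W^{1,2}(\Omega_T;\C^2)$, is Lagrangian, and has trace $u_0(e^{T+i\beta})$.

We apply \eqref{defect} on $\Omega_T\setminus\overline{\Omega_{T-1}}$, in the coordinate $\zeta$. By Stokes' theorem the first integral equals $\pi\mu e^{2\mu T}-\int_{\Gamma_{T-1}}F^*\vartheta$. Since $\partial_{\overline\zeta}G_T=\frac12\chi'\eta\,G_T$, the second is at most $Ce^{2(\mu-q)T}$. As $\mu<q$, we obtain
\begin{equation}\label{expansion}
E(U_T;\Omega_T)=\pi\mu e^{2\mu T}+\EE(U)+o(1)\qquad\text{as }T\to+\infty.
\end{equation}
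On the other hand, $E(U_T;\Omega_T)\ge\pi\mu e^{2\mu T}$ by \eqref{cancel} and \eqref{key}. Thus $\EE(U)\ge0$.

Assume now that $\EE(U)=0$, and write $U=(f,g)$. Let $Z:=P^{-1}(0)$ and $\varphi\in C_c^\infty(\C\setminus Z;\C)$. We have $\int(J(f+\varphi)-Jf)\,dx=0$, and so for $T$ large
$$
Q_+(f_T+\varphi)-Q_+(f_T)=\int_\C\Big(|\nabla(f+\varphi)|^2-|\nabla f|^2-2\la\big(J(f+\varphi)-Jf\big)\Big)dx.
$$
The right-hand side does not depend on $T$. By \eqref{key}, applied to $(f_T+\varphi,g_T)$, and by \eqref{cancel} and \eqref{expansion}, the left-hand side is bounded below by a quantity that tends to zero. Hence the right-hand side is nonnegative for every $\varphi$. The same argument applies to $g$, with $Q_-$ in place of $Q_+$. Setting $\{\la,h\}:=\partial_1\la\,\partial_2h-\partial_2\la\,\partial_1h$, we deduce the Euler--Lagrange equations
\begin{equation}\label{EL}
\Delta f+i\{\la,f\}=0,\qquad\Delta g-i\{\la,g\}=0\qquad\text{in }\C\setminus Z.
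\end{equation}
These equations are elliptic and have real-analytic coefficients. Therefore $f$ and $g$ are real-analytic in the connected set $\C\setminus Z$.

Near infinity $f$ is a constant multiple of $\exp(\mu\log|F|+ip\arg F)$. Since $\mu^2=p^2+p$, it also solves $\Delta f+i\{\log|F|,f\}=0$. Thus $\{\la-\log|F|,f\}=0$. As $Jf\ne0$ near infinity, the real function $\la-\log|F|=-\Re\eta$ is constant there. Since $\eta$ is holomorphic and vanishes at infinity, we get $\eta=0$, that is, $F^p=P$.

It follows that, for a constant $c>0$,
$$
g^p=c\,|P|^{\mu-q}P^q
$$
near infinity and hence, by analyticity, in all of $\C\setminus Z$. Let $w_0$ be a zero of $P$ of multiplicity $n$. Comparing winding numbers along a small circle around $w_0$, we find that $p$ divides $nq$. Since $p$ and $q$ are relatively prime, $n=p$. Hence $P=(w-w_0)^p$ and $F=w-w_0$, and the normalization of $F$ forces $w_0=0$. Thus $U=u_0$ near infinity, and by analyticity in all of $\C\setminus\{0\}$.
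\end{proof}

\section{Proof of the minimality results}\label{sec_proofs}

We shall use the following classical facts.

\begin{enumerate}
\item[(F1)] Let $\mathsf g$ be a measurable field of positive definite symmetric $2\times2$ matrices on $\C$. Assume that the ratio of its eigenvalues is bounded and that $\mathsf g=I$ outside $\DD$. Then there is a quasiconformal homeomorphism $\Phi$ of $\C$ such that $\nabla\Phi^T\nabla\Phi=J\Phi\,\mathsf g/\sqrt{\det\mathsf g}$ almost everywhere. It is holomorphic outside $\overline\DD$ and satisfies $\Phi(z)=z+O(1/z)$. See \cite[Section~5.3]{AIM}.
\item[(F2)] Quasiconformal homeomorphisms and their inverses preserve null sets, and composition with them preserves $W^{1,2}_{\rm loc}$. The chain rule and the change of variables formula hold. See \cite[Chapter~3]{AIM}.
\item[(F3)] If $\Phi$ is as in (F1), then $\Phi(\overline\DD)\subset\overline{B_2}$. Moreover, the univalent functions on $\{|w|>2\}$ of the form $w+O(1/w)$ form a compact family for locally uniform convergence. See \cite[Chapter~2]{Du}.
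\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $u\in\mathcal A_{p,q}$. We first extend $u$ by the cone. The function $\psi$ in \eqref{trace} is continuous, and $e^{ip\psi}\in H^{1/2}$. Locally $\psi$ is a Lipschitz function of $e^{ip\psi}$, so that $\psi\in H^{1/2}$ as well. Hence there is a real-valued function $\Psi\in W^{1,2}(\DD\setminus\overline{B_{1/2}})$ with trace $\psi$ on the inner circle and $0$ on the outer one. For $z=re^{i\theta}$ we set
$$
\tilde u(z):=\begin{cases}u(2z)&\text{if }r<1/2,\\ u_0\big(e^{i(\theta+\Psi(z))}\big)&\text{if }1/2<r<1,\\ u_0(z)&\text{if }r>1.\end{cases}
$$
Then $\tilde u\in W^{1,2}_{\rm loc}(\C;\C^2)$, and $\nabla\tilde u$ has rank at most one in the annulus. Thus $\tilde u$ is Lagrangian. Moreover, neither the area in $\DD$ nor the left-hand side of \eqref{measure} changes if $u$ is replaced by $\tilde u$. From now on we write $u$ for $\tilde u$.

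Let $0<\e<1$. We define
$$
\mathsf g:=\nabla u^T\nabla u+\e|\nabla u|^2I\qquad\text{on }S:=\{z\in\DD:\ \nabla u(z)\ne0\},
$$
and $\mathsf g:=I$ elsewhere. The ratio of the eigenvalues of $\mathsf g$ is at most $1+1/\e$. Let $\Phi_\e$ be given by (F1), and set
$$
F_\e:=\Phi_\e^{-1},\qquad U_\e:=u\circ F_\e.
$$
By (F2) the map $U_\e$ is Lagrangian and conical at infinity. On $S$ we have $\nabla u^T\nabla u\le\mathsf g$ and
$$
\det\mathsf g=|\partial_1u\wedge\partial_2u|^2+(\e+\e^2)|\nabla u|^4.
$$
Therefore
\begin{align*}
E(U_\e;\Phi_\e(\DD))&=\frac12\int_S\tr\big(\mathsf g^{-1}\nabla u^T\nabla u\big)\sqrt{\det\mathsf g}\,dx\\
&\le\int_S\sqrt{\det\mathsf g}\,dx\le A(u;\DD)+\sqrt{2\e}\int_\DD|\nabla u|^2\,dx.
\end{align*}
Taking $\Omega=\Phi_\e(B_r)$ with $r>1$ in \eqref{ren}, we find $\EE(U_\e)=E(U_\e;\Phi_\e(\DD))-\pi\mu$. Proposition~\ref{renorm} now yields
\begin{equation}\label{final}
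0\le\EE(U_\e)\le A(u;\DD)-\pi\mu+\sqrt{2\e}\int_\DD|\nabla u|^2\,dx.
\end{equation}
Letting $\e\to0$, we obtain $A(u;\DD)\ge\pi\mu$.

Assume now that $A(u;\DD)=\pi\mu$. Then $\EE(U_\e)\to0$ by \eqref{final}. By (F3), on $\{|w|>2\}$ the function $F_\e$ is univalent, $|F_\e|>1$, and $U_\e=u_0\circ F_\e$. Along a sequence $\e\to0$, the functions $F_\e$ converge locally uniformly on this set to a holomorphic function $F(w)=w+O(1/w)$ with $|F|\ge1$.

By \eqref{ren} with $\Omega=B_3$, the energies $E(U_\e;B_3)$ are bounded. Since the traces on $\partial B_3$ converge, a further subsequence of $(U_\e)$ converges weakly in $W^{1,2}_{\rm loc}(\C;\C^2)$ to a map $U$, which equals $u_0\circ F$ on $\{|w|>2\}$. The map $U$ is Lagrangian, because Jacobians pass to weak $W^{1,2}$ limits in the sense of distributions. By lower semicontinuity, $\EE(U)\le0$. Hence Proposition~\ref{renorm} gives $\EE(U)=0$, $F(w)=w$, and $U=u_0$. In particular $E(U_\e;B_3)\to E(u_0;B_3)$, and so $U_\e\to u_0$ strongly in $W^{1,2}(B_3;\C^2)$.

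Let $\phi$ be bounded and continuous. For a map $v$ and a set $\Omega$ we write
$$
A_\phi(v;\Omega):=\int_\Omega\phi(v)\,|\partial_1v\wedge\partial_2v|\,dx.
$$
By (F2) and (F3),
$$
A_\phi(U_\e;B_3)=A_\phi(u;\DD)+A_\phi\big(u_0;F_\e(B_3)\setminus\DD\big).
$$
The left-hand side converges to $A_\phi(u_0;B_3)$, by the strong convergence. The last term converges to $A_\phi(u_0;B_3\setminus\DD)$, since $F_\e$ tends to the identity uniformly on $\partial B_3$. Thus $A_\phi(u;\DD)=A_\phi(u_0;\DD)$. As $u_0$ is injective, this is \eqref{measure}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{double}]
Let $v\in\mathcal V_2$ and let $u(z):=\sqrt{2/3}\,(z,v(z))$. The map $u$ is Lagrangian and coincides with $u_{1,2}$ on $\partial\DD$, so that $u\in\mathcal A_{1,2}$. Since $Jv=1$, we have
$$
|\partial_1u\wedge\partial_2u|=\tfrac23\sqrt{2+|\nabla v|^2}=\tfrac23\big(\sigma_1(\nabla v)+\sigma_2(\nabla v)\big).
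$$
By Theorem~\ref{main},
\begin{equation}\label{mean}
\frac1\pi\int_\DD\big(\sigma_1(\nabla v)+\sigma_2(\nabla v)\big)\,dx\ge\frac3{\sqrt2}.
\end{equation}
The singular values of $\nabla v_2$ are $\sqrt2$ and $1/\sqrt2$ almost everywhere, and their sum is $3/\sqrt2$. By Jensen's inequality and the monotonicity of $w$ we deduce that
$$
\int_\DD W(\nabla v)\,dx\ge\pi\,w(3/\sqrt2)=\int_\DD W(\nabla v_2)\,dx.
$$

If equality holds, then it holds in \eqref{mean}, because $w$ is strictly increasing. We apply \eqref{measure} with $\phi=\min\{1,\operatorname{dist}(\cdot,C_{1,2})\}$. Since the area element of $u$ is positive, we obtain $u(z)\in\overline{C_{1,2}}$ for almost every $z$. The cone is contained in the graph of $v_2$, which is invariant under dilations. Hence $v=v_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{unstable}]
Let $c:=N-1/N$ and $t:=\log r$. For $h=\sum_kh_k(t)e^{ik\theta}\in W^{1,2}(\DD;\C)$ we set
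$$
Q(h):=\int_\DD|\nabla h|^2\,dx-2c\int_{-\infty}^0\int_{B_{e^t}}Jh\,dx\,dt=2\pi\sum_k\int_{-\infty}^0\big(|h_k'|^2+k(k-c)|h_k|^2\big)\,dt.
$$
On $\mathcal V_N$ the form $Q$ differs from the Dirichlet integral by a constant. Since $N(N-c)=1$, the map $v_N=N^{-1/2}e^{t+iN\theta}$ is a critical point of $Q$. Therefore, if $v\in\mathcal V_N$ and $v-v_N$ is smooth and compactly supported in $\DD\setminus\{0\}$, then
\begin{equation}\label{diff}
\int_\DD|\nabla v|^2\,dx-\int_\DD|\nabla v_N|^2\,dx=Q(v-v_N).
\end{equation}

Let $\xi\in C_c^\infty(-\infty,0)$ be real-valued and not identically zero, and let $\xi_n(t):=\xi(t/n)$. The vector field
$$
Y:=2\xi_n\cos2\theta\,e_r-(\xi_n+\xi_n')\sin2\theta\,e_\theta
$$
is smooth, divergence-free, and compactly supported in $\DD\setminus\{0\}$. If $\Psi_\tau$ is its flow, then $v_N\circ\Psi_\tau\in\mathcal V_N$. Moreover, $v_N\circ\Psi_\tau-v_N=\tau\varphi+O(\tau^2)$ in $C^1$, where
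$$
\varphi=\nabla v_N\,Y=\frac{\xi_n}{2\sqrt N}\Big((2-N)e^{i(N+2)\theta}+(2+N)e^{i(N-2)\theta}\Big)-i\sqrt N\,\xi_n'\sin2\theta\,e^{iN\theta}.
$$
We have
$$
(N-2)^2(N+2)(N+2-c)+(N+2)^2(N-2)(N-2-c)=-6(N^2-4).
$$
Hence, as $n\to\infty$,
$$
Q(\varphi)=-\frac{3\pi(N^2-4)}N\,n\int_{-\infty}^0\xi^2\,dt+O(1).
$$
For $N\ge3$ this is negative when $n$ is large. By \eqref{diff}, the map $v_N\circ\Psi_\tau$ then has less energy than $v_N$ for small $\tau\ne0$.
\end{proof}

\begin{remark}
The last computation is the counterpart of the instability of the $(1,N)$ cone found in \cite{SW}. The competitors are inner variations of $v_N$. For $N\ge3$ this is at odds with the minimality under inner variations that, as we understand it, is stated in \cite{BD} for every $N$. No result of that paper is used here.
\end{remark}

\end{document}
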